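\documentclass[11pt, a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\N}{\mathcal N}
\newcommand{\cns}{c_{\mathrm{NS}}}
\newcommand{\var}{\operatorname{Var}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\title[Nodal domains of random eigenfunctions on the torus]
{The number of nodal domains of random eigenfunctions on the torus: variance and limit laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the fluctuations of the number of nodal domains of a Gaussian
eigenfunction on the two-dimensional torus, with eigenvalue $4\pi^2n$ of
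multiplicity $\N$. We prove that the variance is $O(n^2/\N)$ for every $n$,
and that this bound is sharp.

Under a regularity condition on the directions of the frequencies, we find the
coefficient of $n^2/\N$ and prove a central limit theorem. The coefficient is a
multiple of the squared gradient of the Nazarov--Sodin constant. It is positive
for a continuum of angular distributions and vanishes for the uniform one. For
almost all $n$ the variance is $O(n^2/\N^{3/2+\delta})$. We also identify the
fluctuations of the next order, $n/\N$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Let $S$ be the set of positive integers which are sums of two squares. For
$n\in S$ put $\Lambda=\{\lambda\in\Z^2:|\lambda|^2=n\}$ and $\N=\#\Lambda$.
Oravecz, Rudnick and Wigman \cite{ORW} proposed to model a typical Laplace
eigenfunction on $\R^2/\Z^2$ of eigenvalue $4\pi^2n$ by
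$$
f(x)=\frac1{\sqrt\N}\sum_{\lambda\in\Lambda}a_\lambda e^{2\pi i\lambda\cdot x},
$$
where the $a_\lambda$ are standard complex Gaussians, independent except that
$a_{-\lambda}=\overline{a_\lambda}$. One wants to know how much the nodal set of
$f$ fluctuates, and how the answer depends on the angular distribution
$$
\mu_n=\frac1\N\sum_{\lambda\in\Lambda}\delta_{\theta_\lambda},\qquad
\theta_\lambda=\arg\lambda\in\R/2\pi\Z .
$$

For the Leray measure of the nodal set, the variance divided by the squared mean
has order $1/\N$ \cite{ORW}. For the length it has order $1/\N^2$
\cite{KKW}. The absence of a term of order $1/\N$ there is known as \emph{Berry
cancellation}, after \cite{Berry}. In both cases the order of magnitude does not
depend on $\mu_n$. Both quantities are integrals of local densities, so their
variances can be written in terms of the covariance function of $f$.

\subsection{The nodal count}
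Our subject is the number $\nu_n$ of \emph{nodal domains} of $f$, that is, of
connected components of $\{f\ne0\}$. This is not a local quantity.

A \emph{spectral measure} will mean a probability measure $\mu$ on $\R/2\pi\Z$
which is invariant under $\theta\mapsto\theta+\pi$. The uniform measure is
denoted by $\sigma$. Let $f_\mu$ be the centered stationary Gaussian field on
$\R^2$ with covariance $\int e_x\,d\mu$, where
$e_x(\theta)=e^{i(x_1\cos\theta+x_2\sin\theta)}$. The mean number of its closed
nodal lines per unit area is the \emph{Nazarov--Sodin constant} $\cns(\mu)$
\cite{NS2}. Kurlberg and Wigman \cite{KW} showed that $\cns$ is weakly
continuous, and that in our normalization
$\E\nu_n=4\pi^2n\,\cns(\mu_n)+O(\sqrt n)$.

\subsection{Results}
Our first result is the analogue for $\nu_n$ of the bound conjectured for the
nodal volume in \cite{RW}.

\begin{theorem}\label{thm:upper}
For all $n\in S$ we have $\var(\nu_n)\ll n^2/\N$.
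\end{theorem}

We say that $\mu$ is \emph{$K$-regular up to degree $M$} if
$$
K^{-1}\int|P|^2d\sigma\le\int|P|^2d\mu\le K\int|P|^2d\sigma
$$
for all trigonometric polynomials $P$ of degree at most $M$. For almost all
$n\in S$, the measure $\mu_n$ is $2$-regular up to degree $\N^{1-\epsilon}$
(Proposition~\ref{prop:generic}).

We will show that $\cns$ has a gradient at every $\mu$ whose density is bounded
away from zero and infinity. This is the $\pi$-periodic function
$g_\mu\in L^2(\sigma)$ determined by
$$
\frac d{dt}\Big|_{t=0}\cns(\mu+t\phi\sigma)=\int g_\mu\phi\,d\sigma,
\qquad \int g_\mu\,d\mu=0,
$$
where $\phi$ ranges over bounded $\pi$-periodic functions of mean zero. Put
$$
V(\mu)=32\pi^4\int g_\mu^2\,d\mu .
$$
For $t>0$, let $\rho_t$ be the measure whose density with respect to $\sigma$ is
the heat kernel $\sum_{m\in\Z}e^{-8m^2t}e^{4im\theta}$.

\begin{theorem}\label{thm:clt}
Let $n$ run through a sequence along which $\N\to\infty$,
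$\mu_n\Rightarrow\mu$, and $\mu_n$ is $K$-regular up to degree $\sqrt\N$ for
some fixed $K$. Then
$$
\var(\nu_n)=\big(V(\mu)+o(1)\big)\frac{n^2}{\N},
$$
and $\sqrt\N(\nu_n-\E\nu_n)/n$ converges in law to a centered Gaussian of
variance $V(\mu)$.

Every $\rho_t$ is the limit of such a sequence, and $V(\rho_t)>0$ for all $t$ in
an open set which accumulates at $0$. On the other hand, $V(\sigma)=0$.
\end{theorem}

Thus Theorem~\ref{thm:upper} is sharp. In contrast with the Leray measure and
the length, the order of magnitude of the variance depends on the angular
distribution. Berry cancellation can fail for the nodal count, but it holds
generically, with a power saving.

\begin{theorem}\label{thm:generic}
There are $\delta_0>0$ and a subset $S'\subset S$ of relative density one, along
which $\N\to\infty$, such that
$$
\var(\nu_n)\ll \frac{n^2}{\N^{3/2+\delta_0}},\qquad n\in S'.
$$
\end{theorem}

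The last theorem describes what remains after the cancellation. Let $\nu_n[2]$
be the orthogonal projection of $\nu_n$ onto the span of the variables
$|a_\lambda|^2-1$.

\begin{theorem}\label{thm:second}
There is a real square-summable sequence $(b_j)_{j\ge1}$ with the following
properties. Let $Q=4\pi^2\sum_jb_j(\eta_j-1)$, where the $\eta_j$ are
independent exponential variables of mean one.

i) Along $S'$, the variable $\N(\nu_n-\E\nu_n-\nu_n[2])/n$ converges in law to
$Q$, and its variance converges to $\var(Q)$.

ii) If $\N\to\infty$ and
\begin{equation}\label{eq:polygon}
\sum_{0<|m|\le\N/2}|\widehat\mu_n(m)|^2=o(1/\N),
\end{equation}
then $\N(\nu_n-\E\nu_n)/n$ converges in law to $Q$, and
$$
\var(\nu_n)=\Big(16\pi^4\sum_jb_j^2+o(1)\Big)\frac{n^2}{\N^2}.
$$
Sequences satisfying \eqref{eq:polygon} exist.
\end{theorem}

The number $b_j$ is the second derivative of $\cns$ at $\sigma$ in the direction
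$2\cos(2j\theta)\sigma$, computed term by term from the series in
Proposition~\ref{prop:scales}. The law of $Q$ is non-Gaussian unless all the
$b_j$ vanish.

We leave two questions open. We expect that some $b_j$ is nonzero, but do not
prove it, so the order $n^2/\N^2$ in (ii) is established only as an upper bound.
We also expect that $\nu_n[2]$ can be omitted in (i).

\subsection{Related work}
The limit laws of the length and of the Leray measure were found by Wiener chaos
expansions in \cite{MPRW} and \cite{PR}. For the nodal count, Rozenshein
\cite{Ro} proved exponential concentration, following Nazarov and Sodin
\cite{NS1}. His exponent for a deviation of size $\epsilon n$ is of order
$\epsilon^{15}\N$, which corresponds to a variance bound of order
$n^2/\N^{2/15}$.

For random plane waves, the percolation model of Bogomolny and Schmit \cite{BS}
predicts a variance proportional to the area. Nazarov and Sodin \cite{NS3}
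proved a lower bound by a small power on the sphere. Beliaev, McAuley and
Muirhead obtained upper bounds from a covariance formula \cite{BMM3}. At nonzero
levels they obtained lower bounds from the derivative of the mean density with
respect to the level \cite{BMM1}; our gradient $g_\mu$ plays a similar role.
Central limit theorems for component counts are known for fields with rapidly
decaying correlations, see \cite{BMM2,Mc}. We know of no earlier asymptotic
variance or limit law for the number of nodal domains of random toral
eigenfunctions.

\subsection{About the proofs}
Heuristically, once the amplitudes $|a_\lambda|$ are fixed, $f$ looks near a
random point like a Gaussian field with spectral measure
$\N^{-1}\sum|a_\lambda|^2\delta_{\theta_\lambda}$. So $\nu_n/4\pi^2n$ should be
close to the value of $\cns$ at this random measure, and a Taylor expansion
suggests Theorems~\ref{thm:clt} and~\ref{thm:second}. Rotation invariance makes
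$\sigma$ a critical point, which explains the cancellation.

The difficulty lies in the long nodal lines. We sort the lines by their
diameter $r$, measured in wavelengths. Inside a disc of radius $r$ the field
depends, up to a negligible error, on $O(r)$ Gaussian variables. We show in
\S\ref{sec:avg} that averaging a function of these variables over the torus
shrinks its chaos components of order at least three by a factor $r/\N$.

The obvious bound for the density of lines of diameter $r$ is $1/r$. With this
bound every dyadic scale would contribute $1/\N$, as much as the main term in
Theorem~\ref{thm:second}. In \S\ref{sec:long} we improve it to
$r^{-1-\delta}$. The usual percolation methods need positive correlations,
which we do not have. We use instead the fact that the number of nodal lines
separating two points of a disc is a distance in a tree.

Theorem~\ref{thm:upper} is proved separately in \S\ref{sec:upper}. The facts
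about directions of lattice points are proved in the appendix.

\section{Random waves}

\subsection{The basic setup}
We rescale so that $\Delta f+f=0$, and call real solutions of this equation on
$\R^2$ \emph{waves}. The torus becomes $\T=\R^2/2\pi\sqrt n\,\Z^2$, of area
$A=4\pi^2n$, and $f=f_{\mu_n}$. We write $\langle\cdot\rangle$ for the mean over
$\T$, $B_r$ for the disc of radius $r$ about the origin, and
$\tau_xf=f(x+\cdot)$. A spectral measure is \emph{symmetric} if it is invariant
under $\theta\mapsto\theta+\pi/2$, as $\mu_n$ is. Implied constants, and
constants $c,C>0$, may depend on the regularity constant $K$.

Almost surely the nodal set in $\T$ is a disjoint union of smooth closed curves,
whose number differs from $\nu_n$ by at most one. Let $Z$ be the number of these
curves divided by $A$. Courant's theorem gives $Z\ll1$. Since $\N\le8\sqrt n$,
it suffices to prove the theorems with $AZ$ in place of $\nu_n$.

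Let $H_\mu$ be the real Hilbert space of $u\in L^2(\mu)$ with
$u(\theta+\pi)=\overline{u(\theta)}$. Let $W$ be the standard Gaussian process
on $H_\mu$, extended complex-linearly. Then $f_\mu(x)=W(e_x)$. For a
square-integrable function $F$ of the field, $F[q]$ denotes its component in the
$q$-th Wiener chaos. It has a symmetric kernel $T\in H_\mu^{\otimes q}$, with
$\|F[q]\|_2^2=q!\,\|T\|^2$. The kernel of $F[q]\circ\tau_x$ is
$e_x^{\otimes q}T$.

\subsection{Additive relations}
As observed by Zygmund \cite{Zy}, a nonzero vector has at most two
representations as an ordered sum $\lambda+\lambda'$ with
$\lambda,\lambda'\in\Lambda$. Hence four frequencies with sum zero form two
antipodal pairs, and every $h$ in the eigenspace satisfies
\begin{equation}\label{eq:zyg}
\langle|h|^4\rangle\le3\langle|h|^2\rangle^2 .
\end{equation}
We also use Bourgain's estimate \cite[Theorem 2.2]{KKW}: as $\N\to\infty$,
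\begin{equation}\label{eq:six}
\#\{(\lambda_1,\dots,\lambda_6)\in\Lambda^6:\lambda_1+\dots+\lambda_6=0\}=o(\N^4).
\end{equation}

\subsection{Truncation}
Every wave has an expansion
$$
f(x)=\sum_{m\in\Z}i^m\alpha_mJ_m(|x|)e^{im\arg x},
$$
and for $f_\mu$ we have $\alpha_m=W(e^{-im\theta})$. The partial sum $f^M$ over
$|m|\le M$ is again a wave. A function $F$ of the wave \emph{has degree $M$} if
it depends only on $f^M$. Its chaos kernels then lie in the tensor powers of the
space $V_M\subset H_\mu$ of trigonometric polynomials of degree at most $M$.

The next lemma is a stability estimate of the kind used in \cite{NS1}.

\begin{lemma}\label{lem:stable}
Let $\mu$ be $K$-regular up to degree $1$, and let $f=f_\mu$ and
$f_t=f+t(f^M-f)$. Outside an event of probability $O(e^{-cM})$, the zero set of
$f_t$ in $B_{M/4}$ is nonsingular for $0\le t\le1$ and moves with normal speed
$O(e^{-3M/8})$. Given two points and a circle of radius at least $1$ in
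$B_{M/4}$, we may also require that it avoids the points and stays transversal
to the circle.
\end{lemma}

\begin{proof}
We may take $M$ large. For $|m|\ge M$ and $0\le s\le M/4$ we have
$|J_m(s)|\le(s/2)^{|m|}/|m|!\le e^{-|m|}$. Hence
$\E\|f-f^M\|_{C^1(B_{M/4})}\ll e^{-M}$, and this norm is at most $e^{-M/2}$
except with probability $O(e^{-M/2})$.

Put $\eta=e^{-M/8}$. Except with probability $O(M^2\eta^{1/2})$, the $C^2$ norm
of $f$ on $B_{M/4+1}$ is at most $\eta^{-1/4}$. In that case a point of
$B_{M/4}$ with $|f|+|\nabla f|<\eta$ is the center of a disc of radius
$\eta^{5/4}$ on which $|f|+|\nabla f|\le C\eta$. The vector $(f(x),\nabla f(x))$
has bounded density, so the expected area of the set of such points is
$O(M^2\eta^3)$. Therefore $|f|+|\nabla f|\ge\eta$ throughout $B_{M/4}$, except
with probability $O(M^2\eta^{1/2})$.

The same argument applies to $f$ and its tangential derivative on the circle,
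where an arc of length $\eta^{5/4}$ is compared with an expected length
$O(M\eta^2)$. At the two points, $|f|\ge\eta$ except with probability $O(\eta)$.
The claims follow, since the normal speed is $|f^M-f|/|\nabla f_t|$.
\end{proof}

\begin{lemma}\label{lem:zeros}
The number of zeros of $f_\mu$ on a segment of length $s$ has $L^4$ norm
$O(1+s)$, uniformly in $\mu$.
\end{lemma}

\begin{proof}
It suffices to take $s=1$. The restriction of $f_\mu$ to a line is an entire
function $u$ with $\E|u(z)|^2\le e^{2|z|}$, and $u(0)$ is a standard Gaussian.
By Jensen's formula $u$ has at most $\log(\max_{|z|\le e}|u|/|u(0)|)$ zeros in
the unit disc. All moments of this quantity are uniformly bounded.
\end{proof}

\section{An upper bound for the variance}\label{sec:upper}

We use Gaussian interpolation, as in \cite{BMM3}, and estimate the resulting
gradient by duality with \eqref{eq:zyg}. The eigenfunction $f$ is a standard
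Gaussian vector in the real eigenspace, for the norm
$|h|_*^2=\N\langle h^2\rangle$. Note that $\sup|h|\le|h|_*$. We write $D$ for
the gradient on this space. With $f'$ an independent copy of $f$, let
$$
Z_s(f)=\E_{f'}Z(e^{-s}f+\epsilon f'),\qquad\epsilon=\sqrt{1-e^{-2s}} .
$$
Put $jf=(f,\sqrt2\,\nabla f)$. By symmetry of $\mu_n$, each $jf(x)$ is a
standard Gaussian vector in $\R^3$.

\subsection{The gradient of the smoothed count}

\begin{lemma}\label{lem:grad}
For $0<s\le1$ and all $f,h$ in the eigenspace,
$$
|\partial_hZ_s(f)|\ll\epsilon^{-3}\langle|h|\varphi\rangle,\qquad
\varphi=(1+|\nabla^2f|^2)\exp(-c|jf|^2/\epsilon^2).
$$
\end{lemma}

\begin{proof}
Let $u=e^{-s}f+\epsilon f'$ and $G(x,t)=j(u+th)(x)$. The map
$f'\mapsto G(x,t)$ is a submersion, so by Sard's theorem $0$ is almost surely a
regular value of $G:\T\times\R\to\R^3$. At a zero of $G$ the Jacobian is
$\pm2h\det\nabla^2(u+th)$. So at each zero $(x,t)$ we have $h(x)\ne0$, and $x$
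is a nondegenerate critical point of $-u/h$. As $t$ varies, the nodal set of
$u+th$ undergoes one Morse surgery at each zero of $G$, and otherwise moves by
an isotopy. A surgery changes the number of curves by at most one. Hence
$A|Z(u+th)-Z(u)|$ is at most the number of zeros of $G$ in $\T\times[0,t]$.

Apply the Kac--Rice formula \cite[Theorem 6.2]{AW}, divide by $t$ and let
$t\to0$. This gives
$$
|\partial_hZ_s(f)|\le2\Big\langle|h(x)|\,p_x\,
\E_{f'}\big(|\det\nabla^2u(x)|\;\big|\;ju(x)=0\big)\Big\rangle,
$$
where $p_x\ll\epsilon^{-3}\exp(-e^{-2s}|jf(x)|^2/2\epsilon^2)$ is the density of
$ju(x)$ at $0$. By Gaussian regression the conditional expectation is
$O(1+|jf|^2+|\nabla^2f|^2)$. The term $|jf|^2$ is absorbed by the exponential.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:upper}}
For each fixed $p\ge1$ we have $\E\varphi(x)^p\ll\epsilon^3$. So the lemma gives
$\E|DZ_s|_*\ll1$. The path $f_\tau=f\cos\tau+f'\sin\tau$ has a standard Gaussian
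velocity, independent of its position. Therefore
$\E|Z_s(f)-Z_s(f_\tau)|\ll\tau$, and letting $s\to0$ gives the same bound for
$Z$. Since $Z$ is bounded, choosing $\cos\tau=e^{-2s}$ yields
\begin{equation}\label{eq:smalls}
\var(Z)-\var(Z_s)=\tfrac12\E\big(Z(f)-Z(f_\tau)\big)^2\ll\sqrt s .
\end{equation}

Next put $U=\langle\varphi^{4/3}\rangle$. H\"older's inequality and
\eqref{eq:zyg} give $\langle|h|\varphi\rangle\ll\N^{-1/2}|h|_*U^{3/4}$, so that
$|DZ_s|_*^2\ll\N^{-1}\epsilon^{-6}U^{3/2}$.

To bound $\E U^2$ we remove a singular set, as in \cite{ORW}. The entries of the
cross-covariance matrix of $jf(x)$ and $jf(y)$ are eigenfunctions of $x-y$ with
mean square $O(1/\N)$. By \eqref{eq:zyg}, this matrix has norm at most $1/2$
outside a proportion $O(\N^{-2})$ of pairs $(x,y)$. When its norm is at most
$1/2$, the vector $(jf(x),jf(y))$ is uniformly nondegenerate, and regression
gives $\E(\varphi(x)\varphi(y))^{4/3}\ll\epsilon^6$. For the other pairs,
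Cauchy--Schwarz gives $O(\epsilon^3)$. Thus
$\E U^2\ll\epsilon^6+\epsilon^3\N^{-2}$, while $\E U\ll\epsilon^3$. Since
$\E U^{3/2}\le(\E U\,\E U^2)^{1/2}$ and $\epsilon\asymp\sqrt s$,
$$
\E|DZ_s|_*^2\ll\N^{-1}s^{-3/4}+\N^{-2}s^{-3/2}.
$$

Take $s_0=\N^{-2}$. The Ornstein--Uhlenbeck identity
$\frac d{ds}\var(Z_s)=-2\E|DZ_s|_*^2$ and the Poincar\'e inequality for $Z_1$
give
$$
\var(Z_{s_0})\le2\int_{s_0}^1\E|DZ_s|_*^2\,ds+\E|DZ_1|_*^2\ll\frac1\N .
$$
Together with \eqref{eq:smalls} this proves the theorem. \qed

\section{Averaging over translations}\label{sec:avg}

\subsection{Averaging over a disc}
The first lemma is a Gaussian form of the variance drop inequality (compare
\cite{MB}), combined with the standard local $L^2$ bound for Fourier transforms
of measures on the circle.

\begin{lemma}\label{lem:disc}
Let $1\le M\le t$. If $\mu$ is $K$-regular up to degree $t$ and $F$ has degree
$M$, then
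$$
\var\Big(\avg_{x\in B_t}F(\tau_xf_\mu)\Big)\ll\frac Mt\var F(f_\mu).
$$
\end{lemma}

\begin{proof}
Let $\Pi_x$ be the orthogonal projection of $H_\mu$ onto $e_xV_M$. The lower
regularity bound gives
$$
\|\Pi_xu\|^2\le K\sum_{|m|\le M}\Big|\int u\,e^{-im\theta}\,\overline{e_x}\,d\mu\Big|^2 .
$$
The upper bound, applied to Dirichlet kernels, shows that arcs of length $1/t$
have $\mu$-measure $O(1/t)$. Majorize the indicator of $B_t$ by $\psi(x/t)$,
where $\psi\ge0$ is a Schwartz function with compactly supported Fourier
transform. For $v\in L^2(\mu)$ we get
$$
\avg_{x\in B_t}\Big|\int v\,\overline{e_x}\,d\mu\Big|^2
\ll\iint_{|\theta-\theta'|\le C/t}|v(\theta)v(\theta')|\,d\mu\,d\mu\ll\frac{\|v\|^2}t .
$$
So the operator $\avg_x\Pi_x$ has norm $O(M/t)$.

Let $T$ be the kernel of $F[q]$ for some $q\ge1$, and let
$T'=\avg_xe_x^{\otimes q}T$. The projection $\Pi_x\otimes I$ fixes
$e_x^{\otimes q}T$. Hence
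$$
\|T'\|^2=\avg_x\big((\Pi_x\otimes I)T',e_x^{\otimes q}T\big)
\le\big(\avg_x\|(\Pi_x\otimes I)T'\|^2\big)^{1/2}\|T\|
\ll\sqrt{M/t}\,\|T'\|\,\|T\| .
$$
Now sum over $q$.
\end{proof}

\subsection{Averaging over the torus}
For $f=f_{\mu_n}$ write $\overline F=\langle F(\tau_xf)\rangle$. The kernel of
$\overline F[q]$, viewed as a function on $\Lambda^q$, is the kernel of $F[q]$
restricted to the tuples with sum zero.

\begin{lemma}\label{lem:torus}
Let $\mu_n$ be $K$-regular up to degree $M\ge1$, and let $F$ be bounded and of
degree $M$.

i) Uniformly for $q\ge3$, we have $\|\overline F[q]\|_2\ll(M/\N)\|F[q]\|_2$.

ii) If $F$ and $M$ are fixed and $\N\to\infty$, then
$\sum_{q\ge6}\|\overline F[q]\|_2^2=o(\N^{-2})$.
\end{lemma}

\begin{proof}
i) Put $p=K(2M+1)/\N$. A trigonometric polynomial of degree at most $M$
satisfies
$$
\sup|P|^2\le(2M+1)\int|P|^2d\sigma\le p\sum_{\lambda\in\Lambda}|P(\theta_\lambda)|^2 .
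$$
Apply this to the kernel $T$ of $F[q]$ in its first two variables:
$$
|T(\lambda_1,\dots,\lambda_q)|^2\le
p^2\sum_{\lambda,\lambda'}|T(\lambda,\lambda',\lambda_3,\dots,\lambda_q)|^2 .
$$
Given $\lambda_3,\dots,\lambda_q$, at most two pairs $(\lambda_1,\lambda_2)$
satisfy $\sum\lambda_i=0$ and $\lambda_1+\lambda_2\ne0$. Also, the three
pairwise sums of $\lambda_1,\lambda_2,\lambda_3$ cannot all vanish. As $T$ is
symmetric,
$$
\sum_{\sum\lambda_i=0}|T|^2\le
3\sum_{\substack{\sum\lambda_i=0\\ \lambda_1+\lambda_2\ne0}}|T|^2
\le6p^2\sum_{\Lambda^q}|T|^2 .
$$

ii) Let $\kappa(x)=\|\Pi_0\Pi_x\|\le1$. The covariance of $F[q]$ and
$F[q]\circ\tau_x$ is at most $\kappa(x)^q\|F[q]\|_2^2$, so the sum in question
is at most $\langle\kappa^6\rangle\var F$. By regularity,
$\kappa(x)\ll\sum_{|m|\le2M}|\int e_xe^{im\theta}d\mu_n|$. Now \eqref{eq:six}
gives $\langle\kappa^6\rangle=o(\N^{-2})$.
\end{proof}

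\section{Bounding the number of long nodal lines}\label{sec:long}

For $r\ge1$, let $X_r$ be the number of components of the zero set of $f_\mu$ in
$\R^2$ which meet $B_r$ and have diameter at least $r/2$. Unbounded components
are included. Each of them meets the square grid of mesh $r/4$ in $[-2r,2r]^2$,
so Lemma~\ref{lem:zeros} gives
\begin{equation}\label{eq:trivial}
\|X_r\|_2\ll r .
\end{equation}

\begin{proposition}\label{prop:long}
There is $\delta=\delta(K)\in(0,1/2)$ such that $\|X_r\|_2\ll r^{1-\delta}$
whenever $\mu$ is symmetric and $K$-regular up to degree $r$.
\end{proposition}

This is a tortuosity estimate in the spirit of Aizenman and Burchard \cite{AB},
whose method was applied to nodal lines in \cite{Ve}. Our proof uses a
first-passage distance; such distances for Gaussian fields were studied in
\cite{DG}.

\subsection{A tree distance}
For an open disc $\Omega$ and $a,b\in\Omega$, let $d_\Omega(a,b)$ be the least
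number of times that $f$ vanishes along a path in $\Omega$ from $a$ to $b$. It
satisfies the triangle inequality, and can only decrease when $\Omega$ is
enlarged.

Almost surely the zero set meets $\overline\Omega$ in finitely many disjoint
smooth circles and arcs, transversal to the boundary. Each of them separates
$\Omega$. So the components of $\Omega\setminus f^{-1}(0)$ are the vertices of a
tree, and $d_\Omega$ is the distance in that tree. In particular, for points off
the zero set, the distances $d_{ij}=d_\Omega(a_i,a_j)$ satisfy the four-point
inequality
\begin{equation}\label{eq:four}
d_{02}+d_{13}\le\max(d_{01}+d_{23},\ d_{03}+d_{12}).
\end{equation}
Applied to a square, this says that the diagonals cost no more than the sides,
although they are longer by a factor $\sqrt2$. This is the source of the saving.

For $v\in\R^2$ let $Y(v)=d_\Omega(0,v)$, where $\Omega$ has center $v/2$ and
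radius $|v|$. By translation, this attaches a disc and a variable $Y$ to every
segment. Lemma~\ref{lem:zeros} gives $\|Y(v)\|_4\ll1+|v|$.

\begin{lemma}\label{lem:Y}
Let $\mu$ be $K$-regular up to degree $t$, and let $1\le|v|\le t/9$. Then
$$
\Big\|\avg_{x\in B_t}Y(v)\circ\tau_x-\E Y(v)\Big\|_2\ll\sqrt{|v|/t}\;\|Y(v)\|_2+1 .
$$
\end{lemma}

\begin{proof}
Take $M=\lceil8|v|\rceil$. Let $Y'$ be the minimum of $M^2$ and the value of
$Y(v)$ for the wave $f^M$. By Lemma~\ref{lem:stable}, $Y'=\min(Y(v),M^2)$ except
with probability $O(e^{-cM})$. Hence
$$
\|Y(v)-Y'\|_2\ll M^{-2}\|Y(v)\|_4^2+M^2e^{-cM/2}\ll1 .
$$
Now apply Lemma~\ref{lem:disc} to $Y'$, which has degree $M$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:long}}
Put $y_p(s)=\sup_{|v|\le s}\|Y(v)\|_p$ for $p=1,2$. Let $L\ge100$ be an integer,
to be fixed below. We claim that if $s\ge1$ and $\sqrt2Ls\le r$, then
\begin{equation}\label{eq:rec}
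y_p(\sqrt2Ls)\le pL\,y_1(s)+CL^{3/4}y_2(s)+CL,\qquad p=1,2,
\end{equation}
with $C$ independent of $L$.

Write a vector of length at most $\sqrt2Ls$ as $w=L(v+v^\perp)$, where
$|v|\le s$ and $\perp$ is rotation by $\pi/2$. If $|v|<1$ then
$\|Y(w)\|_2\ll L$, so suppose $|v|\ge1$. Consider the square with vertices
$a_0=0$, $a_1=Lv$, $a_2=w$, $a_3=Lv^\perp$. The same disc $\Omega$ is attached
to both diagonals. We have $d_{02}=Y(w)$, and $d_{13}$ has the same law because
$\mu$ is symmetric.

Let $[a,b]$ be a side of the square and let $t=\sqrt L|v|$. For $x\in B_t$, join
$a$ to $b$ by the broken line through $a+x$ and $b+x$. Cut its middle segment
into $L$ equal pieces, and each of the other two into $\lceil\sqrt L\rceil$
equal pieces. All pieces have length at most $|v|$. The discs attached to them
lie within distance $t+|v|$ of the square, hence in $\Omega$. So
$d_\Omega(a,b)$ is at most the sum of the corresponding variables $Y$. Average
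this bound over $x\in B_t$, and apply Lemma~\ref{lem:Y} to each of the $L$
middle pieces. We obtain
$$
d_\Omega(a,b)\le Ly_1(s)+R_{ab},\qquad R_{ab}\ge0,\quad
\|R_{ab}\|_2\ll L^{3/4}y_2(s)+L .
$$
By \eqref{eq:four}, $d_{02}+d_{13}\le2Ly_1(s)+\sum R_{ab}$, where the sum is
over the four sides. Taking expectations and dividing by two gives
\eqref{eq:rec} for $p=1$. Dropping $d_{13}$ and taking $L^2$ norms gives it for
$p=2$.

Let $y=y_1+y_2/10$. For $L$ large in terms of $K$, \eqref{eq:rec} implies
$$
y(\sqrt2Ls)\le\tfrac65L\,y(s)+2CL .
$$
Fix such an $L$ and define $\delta$ by $(\sqrt2L)^{1-\delta}=\frac65L$. Then
$0<\delta<1/2$, since $\frac65<\sqrt2$. Iteration gives
$y(r)\ll r^{1-\delta}$.

Finally, cover $B_r$ by $O(1)$ discs of radius $r/20$. Around the center of each
draw a regular $200$-gon of circumradius $r/6$. Replace every side by a path
with the fewest zeros in the disc attached to that side. The result is a closed
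curve which winds once around the annulus with radii $r/10$ and $r/5$. A nodal
line of diameter at least $r/2$ which meets the small disc must meet this curve.
So $X_r$ is bounded by a sum of $O(1)$ variables $Y$, and
$\|X_r\|_2\ll y_2(r)\ll r^{1-\delta}$. \qed

\section{A formula for the nodal count}

\subsection{Sorting the nodal lines by diameter}
From now on $r$, $M$ and $R$ are powers of two, except in the appendix. Let
$\chi_r$ be the function which is supported in $[r/2,2r]$, equals $1$ at $r$,
and is continuous and linear on either side of $r$ in its support. Then
$\sum_{r\ge1}\chi_r=1$ on $[1,\infty)$. For a wave $f$ put
$$
G_r(f)=\sum_\gamma\chi_r(\diam\gamma)\,
\frac{(r-\dist(0,\gamma))_+}{\int_{\R^2}(r-\dist(x,\gamma))_+\,dx},
$$
where $\gamma$ runs over the nonsingular compact components of the zero set.
Each $\gamma$ is the outer boundary of its own nodal domain. By the Faber--Krahn
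inequality $\diam\gamma>1$, and $B_{3r}$ contains $O(r^2)$ such curves. Only
curves in $B_{3r}$ contribute, each with weight $O(r^{-2})$. Hence $G_r\ll1$ and
$G_r\ll X_r/r^2$.

The weights are Lipschitz in the Hausdorff distance. So Lemma~\ref{lem:stable}
gives
\begin{equation}\label{eq:Gstable}
\|G_r(f_\mu)-G_r(f_\mu^M)\|_2\ll e^{-cM},\qquad M\ge16r .
\end{equation}
For $M\ge16$ define
$$
S_M(f)=\sum_{1\le r\le M/16}G_r(f^M),\qquad F_M=S_M-S_{M/2},\qquad S_8=0 .
$$
The function $F_M$ is bounded and has degree $M$. It is unchanged if $f$ is
rotated about the origin or multiplied by a nonzero constant. In particular it
is even, so its odd chaos components vanish.

\begin{proposition}\label{prop:scales}
i) If $\mu$ is $K$-regular up to degree $1$, then $\|F_M(f_\mu)\|_2\ll M^{-1}$
and $\cns(\mu)=\sum_M\E F_M(f_\mu)$.

ii) If $\mu$ is symmetric and $K$-regular up to degree $M$, then
$\|F_M(f_\mu)\|_2\ll M^{-1-\delta}$.

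iii) If $\mu_n$ is $K$-regular up to degree $R\ge16$, then
$$
\Big\|Z-\sum_{M\le R}\overline{F_M}\Big\|_2\ll R^{-1-\delta}.
$$
\end{proposition}

\begin{proof}
By \eqref{eq:Gstable}, $\|F_M\|_2\ll M^{-2}\|X_{M/16}\|_2+e^{-cM}$. The norm
bounds in (i) and (ii) follow from \eqref{eq:trivial} and
Proposition~\ref{prop:long}.

The rest is a weighted form of the integral-geometric sandwich of \cite{NS2}.
Put $r_0=R/16$. The quantity $A\sum_{r\le r_0}\overline{G_r}$ counts each nodal
line in $\T$ with a weight in $[0,1]$. The weight is $1$ if the lifts of the
line to $\R^2$ have diameter at most $r_0$. Regularity forces $2R<\N$, so
$r_0$ is less than the injectivity radius $\pi\sqrt n$ of $\T$. The
$r_0$-neighbourhood of each remaining line therefore has area at least
$\pi r_0^2$, and
$$
0\le Z-\sum_{r\le r_0}\overline{G_r}\le\frac{\overline{X_{r_0}}}{\pi r_0^2}.
$$
Now (iii) follows from Proposition~\ref{prop:long} and \eqref{eq:Gstable}. The
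same count in a square whose side tends to infinity gives
$$
0\le\cns(\mu)-\sum_{r\le r_0}\E G_r(f_\mu)\le\frac{\E X_{r_0}}{\pi r_0^2}\ll\frac1{r_0},
$$
which completes the proof of (i).
\end{proof}

\subsection{Differentiating in the spectral measure}\label{sec:diff}
Let $F$ be bounded and of degree $M$. The definition of $f_\mu$ makes sense for
measures of any finite mass. Take a basis $(P_i)$ of $V_M$ which is orthonormal
in $L^2(\sigma)$. Then $F(f_\mu)$ is a fixed function of the Gaussian vector
$(W(P_i))\in\R^{2M+1}$. Its covariance matrix $\Sigma(\mu)$ is linear in $\mu$,
and is unitarily equivalent to the Toeplitz matrix
$(\widehat\mu(j-k))_{|j|,|k|\le M}$. For a signed $\pi$-periodic measure
$\omega$ put
$$
\|\omega\|_{(M)}^2=\sum_{|m|\le M}|\widehat\omega(m)|^2 .
$$
The Hilbert--Schmidt norm of $\Sigma(\omega)$ is at most
$\sqrt{2M+1}\,\|\omega\|_{(2M)}$.

Suppose that $\mu$ is $K$-regular up to degree $M$. Then
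$\Sigma(\mu)\ge K^{-1}$, so near $\mu$ the expectation of $F$ is a smooth
function of the Fourier coefficients of order at most $2M$. Its first and second
derivatives in directions $\omega,\omega'$ can be written as $\int g\,d\omega$
and $\iint k\,d\omega\,d\omega'$. Here $g(\theta)$ and $k(\theta,\theta')$ are
real $\pi$-periodic trigonometric polynomials of degree at most $2M$ in each
variable, which depend continuously on $\mu$.

\begin{lemma}\label{lem:deriv}
With $\|F\|_2=\|F(f_\mu)\|_2$, we have
$$
\|g\|_{L^2(\sigma)}\ll\sqrt M\,\|F\|_2,\qquad
\Big|\iint k\,d\omega\,d\omega'\Big|\ll M\|F\|_2\|\omega\|_{(2M)}\|\omega'\|_{(2M)} .
$$
\end{lemma}

\begin{proof}
Pass to coordinates $z$ in which the Gaussian vector is standard. Put
$B=\Sigma(\mu)^{-1/2}\Sigma(\omega)\Sigma(\mu)^{-1/2}$, and define $B'$ from
$\omega'$ in the same way. The two derivatives of the Gaussian density are the
density multiplied by the Wick products $\frac12\,{:}(Bz,z){:}$ and
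$\frac14\,{:}(Bz,z)(B'z,z){:}$. Their $L^2$ norms are $O(\|B\|_{HS})$ and
$O(\|B\|_{HS}\|B'\|_{HS})$. Apply Cauchy--Schwarz, taking $\omega=g\sigma$ for
the first bound.
\end{proof}

Write $g_{M,\mu}$ and $k_{M,\mu}$ for these polynomials when $F=F_M$. We record
three consequences.

\subsubsection{The gradient}
If $\mu$ has a density with values in $[1/K,K]$, then
$\|g_{M,\mu}\|_{L^2(\sigma)}\ll M^{-1/2}$. So $g_\mu=\sum_Mg_{M,\mu}$ converges
in $L^2(\sigma)$, uniformly over such $\mu$. Hence $\cns$ is continuously
differentiable along any family of such densities $\phi_t$ which is $C^1$ in the
uniform norm, and
\begin{equation}\label{eq:gradient}
\frac d{dt}\cns(\phi_t\sigma)=\int g_{\phi_t\sigma}\,\partial_t\phi_t\,d\sigma .
\end{equation}
Since $\E F_M(f_{t\mu})$ does not depend on $t>0$, we have
\begin{equation}\label{eq:euler}
\int g_{M,\mu}\,d\mu=0 .
\end{equation}
Thus $g_\mu$ is the gradient described in the introduction.

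\subsubsection{The uniform measure}
By rotation invariance $g_{M,\sigma}$ is constant, and by \eqref{eq:euler} it is
zero. In particular $V(\sigma)=0$. Likewise $k_{M,\sigma}$ is an even function
of $\theta-\theta'$. Differentiating \eqref{eq:euler} at $\sigma$ shows that it
has mean zero. So
\begin{equation}\label{eq:k}
k_{M,\sigma}(\theta,\theta')=\sum_{j=1}^Mb_{j,M}\cos2j(\theta-\theta'),
\end{equation}
where $b_{j,M}$ is the second derivative of $\E F_M$ at $\sigma$ in the
direction $2\cos(2j\theta)\sigma$.

\subsubsection{Measures close to uniform}
Let $\mu_n$ be $2$-regular up to degree $M$. Every measure on the segment from
$\sigma$ to $\mu_n$ is symmetric and $2$-regular up to degree $M$. Integrate the
second bound of Lemma~\ref{lem:deriv} along this segment, using
$g_{M,\sigma}=0$ and Proposition~\ref{prop:scales}(ii). Combined with the first
bound, this gives
\begin{equation}\label{eq:gsmall}
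\|g_{M,\mu_n}\|_{L^2(\sigma)}\ll M^{-\delta}\min\big(M^{-1/2},\ \|\mu_n-\sigma\|_{(2M)}\big).
\end{equation}

\subsection{The second and fourth chaos}
Let $\Lambda^+$ contain one point of each antipodal pair in $\Lambda$. Put
$\xi_\lambda=|a_\lambda|^2-1$ and
$\zeta_\lambda=\frac12(|a_\lambda|^4-4|a_\lambda|^2+2)$.

\begin{lemma}\label{lem:chaos}
Let $F$ be bounded and of degree $M$, let $\mu_n$ be $K$-regular up to degree
$M$, and let $g,k$ be taken at $\mu_n$. Then, with all sums over $\Lambda^+$,
\begin{align*}
\overline F[2]&=\frac2\N\sum_\lambda g(\theta_\lambda)\xi_\lambda,\\
\overline F[4]&=\frac2{\N^2}\sum_{\lambda\ne\lambda'}
k(\theta_\lambda,\theta_{\lambda'})\xi_\lambda\xi_{\lambda'}
+\frac2{\N^2}\sum_\lambda k(\theta_\lambda,\theta_\lambda)\zeta_\lambda .
\end{align*}
In particular $\var\overline F[2]=\frac2\N\int g^2d\mu_n$.
\end{lemma}

\begin{proof}
Averaging is the orthogonal projection onto the translation-invariant variables.
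The invariant part of the second chaos has the orthonormal basis $\xi_\lambda$.
By Zygmund's observation, that of the fourth chaos has an orthonormal basis
consisting of the $\zeta_\lambda$ and the products $\xi_\lambda\xi_{\lambda'}$
over unordered pairs $\lambda\ne\lambda'$.

Changing the variance of $a_\lambda$ from $1$ to $s$ adds
$(s-1)(\delta_{\theta_\lambda}+\delta_{\theta_\lambda+\pi})/\N$ to the spectral
measure. At $s=1$, the first two derivatives of the density
$(\pi s)^{-1}e^{-|a_\lambda|^2/s}$ are the density multiplied by $\xi_\lambda$
and by $2\zeta_\lambda$. Therefore
$$
\E(F\xi_\lambda)=\frac{2g(\theta_\lambda)}\N,\quad
\E(F\xi_\lambda\xi_{\lambda'})=\frac{4k(\theta_\lambda,\theta_{\lambda'})}{\N^2},\quad
\E(F\zeta_\lambda)=\frac{2k(\theta_\lambda,\theta_\lambda)}{\N^2}.
$$
These are the stated coefficients.
\end{proof}

\section{The asymptotics of the variance}

\subsection{Proof of Theorem~\ref{thm:clt}}
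The limit $\mu$ is $K$-regular up to every degree, so it has a density with
values in $[1/K,K]$. Let $R$ be the largest power of two with $2R\le\sqrt\N$. By
Proposition~\ref{prop:scales}(iii) we may replace $Z$ by
$\sum_{M\le R}\overline{F_M}$, with an error $o(\N^{-1/2})$ in $L^2$. By
Lemma~\ref{lem:torus}(i) and Proposition~\ref{prop:scales}(ii),
\begin{equation}\label{eq:high}
\Big\|\sum_{q\ge4}\overline{F_M}[q]\Big\|_2\ll\frac{M^{-\delta}}\N,\qquad M\le R .
\end{equation}
This is summable over $M$. Hence, in $L^2$,
$$
\sqrt\N\,(Z-\E Z)=\sum_{M\le R}\frac2{\sqrt\N}\sum_{\lambda\in\Lambda^+}
g_{M,\mu_n}(\theta_\lambda)\xi_\lambda+o(1).
$$
Since $\mu_n$ is regular up to degree $2R$, the term with index $M$ has norm
$O(\|g_{M,\mu_n}\|_{L^2(\sigma)})=O(M^{-1/2})$, uniformly in $n$.

For fixed $R_0$, the polynomial $\sum_{M\le R_0}g_{M,\mu_n}$ converges uniformly
to $\sum_{M\le R_0}g_{M,\mu}$. By Lindeberg's theorem, the sum of the terms with
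$M\le R_0$ converges in law to a centered Gaussian of variance
$2\int(\sum_{M\le R_0}g_{M,\mu})^2d\mu$, and the variances converge too. Letting
$R_0\to\infty$, we obtain the same conclusions for $\sqrt\N(Z-\E Z)$, with
variance $2\int g_\mu^2d\mu$. Multiplying by $(A/n)^2=16\pi^4$ gives $V(\mu)$.

We saw in \S\ref{sec:diff} that $V(\sigma)=0$. Sequences with limit $\rho_t$ are
constructed in Proposition~\ref{prop:special}. As $t\to0$, the measure $\rho_t$
tends to the uniform measure on the four multiples of $\pi/2$. By
\cite[Theorems 1.3 and 1.5]{KW}, $\cns$ is weakly continuous, and among measures
invariant under the symmetries of the square it vanishes exactly at those
supported on four points. So $\cns(\rho_t)$ is positive and tends to $0$ with
$t$. Its derivative is continuous, and is therefore positive on an open set
accumulating at $0$. For $t$ in this set, \eqref{eq:gradient} shows that
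$g_{\rho_t}\ne0$, that is, $V(\rho_t)>0$. \qed

\subsection{Proof of Theorem~\ref{thm:generic}}
Take $K=2$, $\delta=\delta(2)$ and $\epsilon=\delta/2$. Let $S'$ be the set
given by Proposition~\ref{prop:generic}. Along $S'$,
\begin{equation}\label{eq:hyp}
\N\to\infty,\qquad\mu_n\Rightarrow\sigma,\qquad
\mu_n\text{ is $2$-regular up to degree }\N^{1-\epsilon}.
\end{equation}

Consider any sequence satisfying \eqref{eq:hyp}. Let $R$ be the largest power of
two with $2R\le\N^{1-\epsilon}$. Since $(1-\epsilon)(1+\delta)>1$,
Proposition~\ref{prop:scales}(iii) gives
\begin{equation}\label{eq:Zfine}
\Big\|Z-\sum_{M\le R}\overline{F_M}\Big\|_2=o(1/\N).
\end{equation}
The bound \eqref{eq:high} holds for this $R$ as well. So
$\|Z-\E Z-Z[2]\|_2\ll1/\N$. By Lemma~\ref{lem:chaos} and \eqref{eq:gsmall},
\begin{equation}\label{eq:Z2}
\|Z[2]\|_2\ll\frac1{\sqrt\N}\sum_{M\le R}M^{-\delta}
\min\big(M^{-1/2},\ \|\mu_n-\sigma\|_{(2M)}\big)+o(1/\N).
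\end{equation}

For $n\in S'$ we have $\|\mu_n-\sigma\|_{(2M)}^2\le2M\N^{-1+\epsilon}$. Splitting
the sum at $M=\sqrt\N$, we see that it is
$O(\N^{-1/4-\delta/2+\epsilon/2})=O(\N^{-1/4-\delta/4})$. Hence
$\var(Z)\ll\N^{-3/2-\delta/2}$. \qed

\subsection{Proof of Theorem~\ref{thm:second}}
Assume \eqref{eq:hyp}, and fix $M$. By Lemma~\ref{lem:torus}(ii), the components
of $\N\overline{F_M}$ of order at least six tend to zero in $L^2$. In the
formula of Lemma~\ref{lem:chaos} for $\N\overline{F_M}[4]$, the terms with
$\zeta_\lambda$ have total norm $O(\N^{-1/2})$. Also
$k_{M,\mu_n}\to k_{M,\sigma}$ uniformly. By \eqref{eq:k} we get, in $L^2$,
$$
\N\sum_{q\ge4}\overline{F_M}[q]=
\sum_{j=1}^Mb_{j,M}\Big(|\Xi_j|^2-\frac2\N\sum_{\lambda\in\Lambda^+}\xi_\lambda^2\Big)+o(1),
\qquad
\Xi_j=\sqrt{\frac2\N}\sum_{\lambda\in\Lambda^+}e^{2ij\theta_\lambda}\xi_\lambda .
$$
The average of the $\xi_\lambda^2$ tends to $1$ in $L^2$. Since
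$\mu_n\Rightarrow\sigma$, any finite set of the $\Xi_j$ converges in law, with
all moments, to independent standard complex Gaussians. So the right side
converges to $\sum_jb_{j,M}(\eta_j-1)$. The convergence holds jointly for
finitely many $M$, and with second moments.

Comparing variances with \eqref{eq:high} gives
$\sum_jb_{j,M}^2\ll M^{-2\delta}$. Thus the series
$$
b_j=\sum_Mb_{j,M}
$$
converges in $\ell^2$. By \eqref{eq:high} and \eqref{eq:Zfine} we may sum over
$M$ as in the proof of Theorem~\ref{thm:clt}. So $\N(Z-\E Z-Z[2])$ converges to
$\sum_jb_j(\eta_j-1)$, in law and with second moments. This proves (i).

Now assume \eqref{eq:polygon}. By Cauchy--Schwarz,
$\sum_{0<|m|\le\N/2}|\widehat\mu_n(m)|\to0$. So $\mu_n$ is eventually
$2$-regular up to degree $\N/4$, and \eqref{eq:hyp} holds. Inserting
\eqref{eq:polygon} into \eqref{eq:Z2} gives $\|Z[2]\|_2=o(1/\N)$. Together with
Proposition~\ref{prop:special} this proves (ii). \qed

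\appendix
\section{The directions of the lattice points}

For a prime $p\equiv1\bmod4$, let $\theta_p$ be the argument of any Gaussian
prime of norm $p$. Let $n=n_0p^{k-1}$ with $n_0\in S$ and $p\nmid n_0$. By
unique factorization in $\Z[i]$, the multiplicity of $n$ is $k$ times that of
$n_0$, and $\mu_n$ is the convolution of $\mu_{n_0}$ with the uniform measure on
\begin{equation}\label{eq:ap}
\{(2j-k+1)\theta_p:\ 0\le j<k\}.
\end{equation}
We use Kubilius's form \cite{Ku} of Hecke's theorem: uniformly over arcs of
length $\ell$, the number of Gaussian primes with norm at most $x$ and argument
in the arc is
\begin{equation}\label{eq:kub}
\frac{2\ell}\pi\operatorname{Li}(x)+O\big(xe^{-c\sqrt{\log x}}\big).
\end{equation}
In particular every arc contains $\theta_p$ for infinitely many $p$.

\subsection{Special sequences}
Prescribing the angles $\theta_p$ is a standard device, see \cite{Ci,KKW}.

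\begin{proposition}\label{prop:special}
There is a sequence with $\N\to\infty$ satisfying \eqref{eq:polygon}. For each
$t>0$ there is a sequence satisfying the hypotheses of Theorem~\ref{thm:clt}
with $\mu=\rho_t$.
\end{proposition}

\begin{proof}
Take $n=p^{k-1}$ with $|\theta_p-\pi/4k|\le k^{-10}$. Then $\N=4k$, and the
angles lie within $k^{-9}$ of the vertices of a regular $4k$-gon. So
$\widehat\mu_n(m)\ll k^{-8}$ for $0<|m|\le2k$, which gives \eqref{eq:polygon}.

For the second claim, choose $K$ so that the density of $\rho_t$ lies in
$[4/K,K/4]$. Let $n_0$ be a product of $\ell$ distinct primes with
$|\theta_p-\sqrt{t/\ell}|\le\ell^{-2}$. By the central limit theorem,
$\mu_{n_0}\Rightarrow\rho_t$ as $\ell\to\infty$. Fix a small $a>0$, and let
$u_a$ be the uniform measure on $[-a,a]$. The density of $\mu'=\mu_{n_0}*u_a$
converges uniformly to that of $\rho_t*u_a$, so it lies in $[2/K,K/2]$ for large
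$\ell$.

Now take $n=n_0p^{k-1}$ with $|\theta_p-a/k|\le k^{-2}$. By \eqref{eq:ap}, the
measures $\mu_n$ and $\mu'$ differ by $O_a(1/k)$ on every arc. If $P$ has degree
$M$, then Bernstein's inequality bounds the total variation of $|P|^2$ by
$O(M\int|P|^2d\sigma)$. Integration by parts gives
$$
\Big|\int|P|^2d(\mu_n-\mu')\Big|\ll_a\frac Mk\int|P|^2d\sigma .
$$
As $\N=2^{\ell+2}k$, the measure $\mu_n$ is $K$-regular up to degree $\sqrt\N$
once $k$ is large. Let $a\to0$, choosing $\ell$ and then $k$ large enough at
each step.
\end{proof}

\subsection{Typical eigenvalues}
Erd\H os and Hall \cite{EH} bounded the discrepancy and the largest gap of
$\mu_n$ for almost all $n$. We need the following variant.

\begin{proposition}\label{prop:generic}
Let $0<\epsilon<1$. There is a set $S'\subset S$ of relative density one, along
which $\N\to\infty$, such that for $n\in S'$ the measure $\mu_n$ is $2$-regular
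up to degree $\N^{1-\epsilon}$ and
$$
\|\mu_n-\sigma\|_{(M)}^2\le M\N^{-1+\epsilon},\qquad1\le M\le\N .
$$
\end{proposition}

We begin with a random model. The idea of exposing the angles in stages goes
back to Erd\H os and R\'enyi \cite{ER}. Let $\theta_1,\dots,\theta_k$ be
independent uniform angles. Given these, let $\omega$ be the law of
$\sum\pm\theta_i$ with independent fair signs, so that
$\widehat\omega(m)=\prod_i\cos m\theta_i$.

\begin{lemma}\label{lem:model}
Let $0<\epsilon<1$ and $M=2^{(1-\epsilon)k}$. With probability tending to one as
$k\to\infty$, the polynomial
$h(\theta)=\sum_{0<|m|\le M}\widehat\omega(m)e^{im\theta}$ satisfies
$\|h\|_\infty\le1/4$, and $\|\omega-\sigma\|_{(2^j)}^2\le k^22^{j-k}$ for all
integers $0\le j\le2k$.
\end{lemma}

\begin{proof}
The second assertion follows from $\E\,\widehat\omega(m)^2=2^{-k}$ and Markov's
inequality. For the first, put $k_2=\lfloor\epsilon k/2\rfloor$ and
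$k_1=k-k_2$. Define $h_1$ like $h$, using only the first $k_1$ angles. We will
use twice the fact that a subspace of dimension $j$ contains at most $2^j$ sign
vectors.

For even $p$,
$$
\E\int h_1^p\,d\sigma=\sum_{\mathbf m}
\big(2^{-p}\#\{\mathbf e\in\{\pm1\}^p:\mathbf e\cdot\mathbf m=0\}\big)^{k_1},
$$
where the sum is over $\mathbf m\in\Z^p$ with $0<|m_i|\le M$ and $\sum m_i=0$.
If the solutions $\mathbf e$ span a space of dimension $j$, then $j<p$ and the
summand is at most $2^{-(p-j)k_1}$. There are $O_p(M^{p-j})$ such vectors
$\mathbf m$. So the sum is $O_p(M2^{-k_1})=O_p(2^{-\epsilon k/2})$. Use this
with $p=2$, and then with a large $p$ together with Nikolskii's inequality
$\|P\|_\infty\ll M^{1/p}\|P\|_p$. We find that, with probability tending to one,
$$
\|h_1\|_1\le2^{-\epsilon k/5},\qquad\|h_1\|_\infty\le2^{\epsilon k/10}.
$$

Fix such an $h_1$, and let $\boldsymbol\theta$ be the vector of the remaining
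$k_2$ angles. Then $h(\theta)$ is the average of
$h_1(\theta+\mathbf e\cdot\boldsymbol\theta)$ over
$\mathbf e\in\{\pm1\}^{k_2}$. Expand $\E\int h^pd\sigma$ as an average over
$p$-tuples of sign vectors. If a tuple has rank at least $p/2$, then $p/2$ of
the arguments are independent and uniform. Its term is then at most
$(\|h_1\|_1\|h_1\|_\infty)^{p/2}\le2^{-\epsilon kp/20}$. Each vector lies in the
span of its predecessors with conditional probability at most $2^{p-k_2}$. So
the other tuples form a proportion $O_p(2^{-k_2p/2})$, and each of their terms
is at most $2^{\epsilon kp/10}$. Hence
$\E\|h\|_\infty^p\ll_pM2^{-\epsilon kp/20}$, which tends to zero for
$p\ge20/\epsilon$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:generic}]
Let $S(X)=S\cap[1,X]$. We use two classical facts (see \cite{EH}): Landau's
asymptotic $\#S(X)\sim CX/\sqrt{\log X}$, and the normal order
$\N=(\log X)^{\frac12\log2+o(1)}$, valid for almost all $n\in S(X)$.

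Put $y=\exp((\log\log X)^3)$. Divide $(y,\infty)$ into intervals whose endpoints
have ratio $1+1/\log X$. Write $n=n_0p_1\cdots p_k$, where the $p_i$ are the
prime factors exceeding $y$ and congruent to $1$ modulo $4$. The number of
$n\le X$ with two of the $p_i$ in the same interval is
$O(X\log\log X/\log X)=o(\#S(X))$, so we discard them.

Next count the prime factors $p\le y$ with $p\equiv1\bmod4$, with multiplicity.
Their total number over $S(X)$ is
$$
\sum_{p}\sum_{a\ge1}\#S(X/p^a)\ll\#S(X)\log\log y+y\sqrt X .
$$
So almost all $n$ have at most $\sqrt{\log\log X}$ of them. For almost all $n$
we therefore have $2^k=\N^{1-o(1)}$ and $k\asymp\log\log X$.

Group the remaining $n$ into cells, by fixing $n_0$ and the $k$ intervals and
letting each $p_i$ vary in its interval. The multiplicity $\N$ is constant on a
cell. A cell which extends beyond $X$ contains only integers larger than
$X(1+1/\log X)^{-k}=(1-o(1))X$. By Landau's asymptotic we may discard these
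cells too.

Choose $n$ uniformly in a cell, and for each $p_i$ choose a Gaussian prime of
norm $p_i$ at random. The angles $\theta_{p_i}$ are independent. By
\eqref{eq:kub} and the choice of $y$, their distribution functions are within
$O((\log X)^{-100})$ of the uniform one. So they can be coupled to independent
uniform angles with errors of that size. For $|m|\le2\N\le\log X$, this changes
$\prod_i\cos m\theta_{p_i}$ by $O((\log X)^{-98})$.

Apply Lemma~\ref{lem:model} with $\epsilon/2$ in place of $\epsilon$, and note
that $\int|P|^2d\omega=\int|P|^2(1+h)\,d\sigma$ when $P$ has degree at most
$M/2$. Since $2^k=\N^{1-o(1)}$, the law of $\sum\pm\theta_{p_i}$ satisfies both
conclusions of the proposition with probability $1-o(1)$, uniformly over the
cells. Both conclusions are preserved under convolution with the probability
measure $\mu_{n_0}$, and this convolution is $\mu_n$.
\end{proof}

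\end{document}
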